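\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Dynamical scaling of spatial coalescents\\ with mass-dependent migration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider coalescing random walks on $\Z^d$, $d\ge3$, in which a cluster
of mass $x$ jumps at rate $x^{-\alpha}$, starting from a unit mass at every
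site. For $0<\alpha\le1/2$, a range which contains the Stokes--Einstein
exponent $1/3$, we prove that Smoluchowski's mean-field theory becomes exact
as time tends to infinity. The density of clusters is asymptotic to
$c_\alpha(\gamma t)^{-1/(1+\alpha)}$, where $\gamma$ is the escape probability
of simple random walk. The rescaled masses converge in law to the
self-similar profile of Smoluchowski's equation, and the rescaled
configuration converges to a Poisson process. The usual tools of sampling
consistency and voter model duality are not available for this system. They
are replaced by a Lyapunov function for the spatially inhomogeneous
Smoluchowski equation.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

In a spatial coalescent, particles perform random walks and may merge when
they meet. Such systems describe both the genealogy of a geographically
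structured population and the aggregation of particles in a fluid. A guiding
belief is that in dimension $d\ge3$ their long time behavior is given by a
mean-field equation, which sees the lattice only through one constant.

This belief has been confirmed when all particles move at the same rate. For
coalescing random walks on $\Z^d$, Bramson and Griffeath \cite{BG}, building
on Sawyer \cite{Saw}, found the exact asymptotic density and the exponential
limit law of the masses. Arratia \cite{Arr} showed that the rescaled positions
become Poisson. Van den Berg and Kesten \cite{BK} treated other coalescence
rules, and Hermon, Li, Yao and Zhang \cite{HLYZ} other graphs. For the
spatial $\Lambda$-coalescents of \cite{LS}, Angel, Berestycki and Limic
\cite{ABL} used a mean-field comparison to find the order of the number of
survivors.

It is pointed out in \cite{ABL}, and in \cite[\S5.3]{Ber}, that the equation
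behind these results is a special case of Smoluchowski's system. In the
general system a cluster diffuses at a rate which depends on its mass, as it
does in any physical suspension. Smoluchowski's equations have been derived
from particle models by Lang and Nguyen \cite{LN} and, with mass-dependent
rates, by Hammond and Rezakhanlou \cite{HR}. These are Boltzmann--Grad
limits: the system is made more and more dilute, and each particle undergoes
a bounded number of mergers. They do not describe a fixed system at large
times, when the number of mergers is unbounded and correlations might build
up from one scale to the next. Nor do the methods for equal rates apply, since
adding a particle now changes the motion of the others.

We solve the long time problem for the basic lattice model of this kind.
Initially every site of $\Z^d$ holds a cluster of mass $1$. A cluster of mass
$x$ jumps to a uniformly chosen neighbor at rate
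\[
 D(x)=x^{-\alpha}.
\]
If that site is occupied, the two clusters merge and their masses add. This
is a version of the particle coalescence model of Kang and Redner \cite{KR},
who predicted mean-field behavior above two dimensions. Let $m_t(v)$ be the
mass at $v$ at time $t$, let $o$ be the origin, and let $\gamma=\gamma_d$ be
the probability that simple random walk never returns to its starting point.
Put
\[
 s(t)=(\gamma t)^{1/(1+\alpha)},\qquad a_q(x)=1-e^{-qx},\qquad
 b_q(x)=x^{-\alpha}a_q(x),
\]
with $b_q(0)=0$. For $0<\alpha\le1/2$ there is a unique finite measure $F$ on
$(0,\infty)$, with first moment $1$ and finite second moment, such that
$\Phi_F(q)=\int a_q\,dF$ and $\Psi_F(q)=\int b_q\,dF$ satisfy
\begin{equation}\label{profile}
 \Phi_F(q)-q\Phi_F'(q)=(1+\alpha)\Phi_F(q)\Psi_F(q),\qquad q>0
\end{equation}
(see Lemma~\ref{L:mf}). It is the self-similar profile of Smoluchowski's
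coagulation equation with kernel $x^{-\alpha}+y^{-\alpha}$, and does not
depend on $d$. Let $c_\alpha=F((0,\infty))$.

\begin{thm}\label{T:main}
Let $d\ge3$ and $0<\alpha\le1/2$. As $t\to\infty$,
\[
 \P\big(m_t(o)>0\big)\sim c_\alpha\,(\gamma t)^{-1/(1+\alpha)},
\]
and the law of $m_t(o)/s(t)$, given $m_t(o)>0$, converges weakly to
$F/c_\alpha$.
\end{thm}

The second result shows that the positions and masses of different clusters
become independent.

\begin{thm}\label{T:poisson}
Under the same assumptions, the point process
\[
 \sum_{v:\,m_t(v)>0}\delta_{(v/s(t)^{1/d},\ m_t(v)/s(t))}
\]
converges in law, for the vague topology, to the Poisson process on
$\R^d\times(0,\infty)$ with intensity $dz\otimes F(dx)$.
\end{thm}

To our knowledge these are the first exact long time asymptotics for a
spatial coalescent on $\Z^d$, $d\ge3$, whose clusters slow down as they grow.
The initial density is not assumed small, and the dimension is not assumed
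large. In particular the theorems cover $d=3$ and $\alpha=1/3$, the
Stokes--Einstein law for the diffusivity of a sphere of volume $x$.

\begin{rem*}
The essential use of $\alpha\le1/2$ is in Lemma~\ref{L:form}. For every
$\alpha>0$, Lemma~\ref{L:mom} and the Cauchy--Schwarz inequality give
$\P(m_t(o)>0)\asymp t^{-1/(1+\alpha)}$. We do not prove convergence for
$\alpha>1/2$, and we do not treat $d\le2$.
\end{rem*}

\subsection{Heuristics and proof ideas}

Clusters of masses $x$ and $y$ should meet at a rate $\gamma(D(x)+D(y))$
times the product of their densities. Let $\phi$ and $\psi$ be the local
averages of $a_q(m_t)$ and $b_q(m_t)$. Since
\begin{equation}\label{add}
 a_q(x+y)=a_q(x)+a_q(y)-a_q(x)a_q(y),
\end{equation}
we expect that
\begin{equation}\label{pde}
 \partial_t\phi=\Delta\psi-\gamma\phi\psi .
\end{equation}
At time $t$ a typical cluster has mass of order $s=s(t)$, and has made about
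$s$ jumps. The difficulty is that \eqref{pde} is invariant under the
corresponding rescaling. Diffusion never becomes fast compared with
coalescence, so density fluctuations of order one at distance $\sqrt s$ could
persist forever, for instance if slow clusters were to pile up.

We exclude this by means of a function $\cE$ which measures the distance
from $\phi$ to a spatially constant solution $\Phi$, whose companion is
$\Psi$. The derivative of $\cE$ is at most the spatial average of
$-\gamma^2(\phi-\Phi)(\psi-\Psi)$. This has no sign for a single $q$, but its
integral against $q^{\alpha-3}dq$ is nonpositive.

The gradient of $\cE$ in $\phi$ is bounded. It is therefore enough to show that the
particle system solves \eqref{pde} up to an error which is small in $L^1$.
For this we bound the number of mergers from below locally, and from above
on average. The two bounds match because $\phi\psi$ is uniformly integrable.

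Several ingredients have earlier sources. The transform $a_q$ is standard in
coagulation theory \cite{MP}, and weighted norms of it give contraction for
the solvable kernels \cite{CLT}. The pairing argument in Lemma~\ref{L:mom} is
that of \cite{BG} and \cite[\S7]{ABL}. Section~\ref{S:ui} combines the
duality estimate of Pierre and Schmitt \cite{PS}, used for coagulation in
\cite{CDF}, with the obstacle problem of the divisible sandpile \cite{LP}.
The time reversal in Lemma~\ref{L:lower} is in the spirit of \cite{BK}, and
the pair potential in Lemma~\ref{L:upper} is in the spirit of \cite{HR}.

\subsection{Definitions and background}\label{S:defs}

\paragraph{Reduction to a torus.}
Give each site a Poisson clock of rate $1$. Each ring carries a uniform
direction and a uniform mark in $[0,1]$, and moves the cluster at that site
if the mark is at most its jump rate. This constructs the process on $\Z^d$
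and on any torus. We fix a large horizon $T$, write $s=s(T)$, and work up to
time $T$ on the torus $\TT$ of side $\lceil T^2\rceil$. A discrepancy can only
spread along a chain of rings at neighboring sites. Hence the two processes
can be coupled to agree within distance $T$ of $o$ up to time $T$, except with
probability $O(e^{-T})$. All limits are taken as $T\to\infty$.

\paragraph{Ghosts.}
From any time $t_0$ on, we may instead attach the clocks to the clusters.
Label the clusters present at $t_0$, and let $x_i$, $m_i$ and $D_i=D(m_i)$
be the position, mass and rate of cluster $i$ at that time. A cluster formed
later uses the clock of its lowest label. The \emph{ghost} $X_i$ is the path
from $x_i$ which follows the rings of clock $i$ with marks at most $D_i$.
Given the past $\FF_{t_0}$, the ghosts are independent random walks, and
each cluster follows its ghost until its first merger.

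\paragraph{Smoluchowski's equation.}
For a family $(\mu_t)$ of finite measures on $(0,\infty)$ with first moment
$1$, put $\Phi(t,q)=\int a_q\,d\mu_t$ and $\Psi(t,q)=\int b_q\,d\mu_t$. We
call the family a \emph{mean-field solution} if
\begin{equation}\label{ode}
 \partial_t\Phi=-\gamma\Phi\Psi .
\end{equation}
By \eqref{add}, this is the case $f=a_q$ of Smoluchowski's equation
\begin{equation}\label{smol}
 \frac d{dt}\int f\,d\mu_t=\frac\gamma2\iint(D(x)+D(y))
 \big(f(x+y)-f(x)-f(y)\big)\,\mu_t(dx)\mu_t(dy).
\end{equation}
The kernel is bounded on the positive integers, so \eqref{smol} has a unique
solution supported there with $\mu_0=\delta_1$. It conserves mass and has finite moments. We
call it the \emph{reference solution}. See \cite{FL} for the existence of
self-similar profiles for a wide class of kernels, and \cite{MP,CT} for
convergence to them for solvable kernels and for kernels close to a constant.

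\paragraph{Other notations.}
We write $\av f$ for the average of $f$ over $\TT$, and
\[
 \Delta f(v)=\frac1{2d}\sum_{w\sim v}(f(w)-f(v)),\qquad
 \Gamma f(v)=\frac1{2d}\sum_{w\sim v}(f(w)-f(v))^2 .
\]
Thus $\Delta(f^2)=2f\Delta f+\Gamma f$ and $\av{\Gamma f}=-2\av{f\Delta f}$.
Let $P_r=e^{r\Delta}$, with kernel $p_r$. For $r=O(T)$ we use the local
central limit theorem, the usual hitting estimates \cite{LL}, and the bounds
\begin{equation}\label{heat}
 \max p_r\le Cr^{-d/2},\qquad \sum_v\Gamma p_r(v)\le Cr^{-d/2-1},\qquad
 \sum_v|\Delta p_r(v)|\le C/r .
\end{equation}
Let $M_\beta(t)=\E[m_t(o)^\beta;\,m_t(o)>0]$, so that $M_1=1$, and let
$\theta(q)=q^{\alpha-3}$. Constants $c,C$ may change from line to line and
never depend on $T$.

\paragraph{Organization of the paper.}
Section~\ref{S:prelim} contains moment bounds, the positivity of the
quadratic form, and the mean-field limit. Section~\ref{S:lyap} introduces the
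Lyapunov function. Section~\ref{S:ui} proves uniform integrability, and
Section~\ref{S:rate} derives \eqref{pde} from the particle system. The
theorems are proved in Section~\ref{S:end}.

\section{Preliminary lemmas}\label{S:prelim}

\subsection{Moment bounds}

\begin{lemma}\label{L:mom}
For $\alpha>0$, $0<t\le T$, $x>0$ and $0<\beta\le1$,
\begin{gather}
 \P(0<m_t(o)\le x)\le Cx^\alpha/t,\label{light}\\
 M_0(t)\le C/s(t),\qquad M_{\beta-\alpha}(t)\le C_\beta\,s(t)^\beta/t,
 \qquad M_2(t)\le1+Cs(t).\label{moments}
\end{gather}
The reference solution satisfies the same bounds.
\end{lemma}

\begin{proof}
Call a cluster light if its mass is at most $x$, and let $n(u)$ be the mean
density of light clusters at time $u$. It is nonincreasing, and we may assume
$x\ge1$ and $n(t)\ge1/t$. For $u\le t$ let $\ell=\lceil(2/n(u))^{1/d}\rceil$.
Cut $\TT$ into boxes with sides between $\ell$ and $2\ell$, and pair up the
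light clusters in each box, leaving at most one. The mean density of pairs
is at least $n(u)/4$.

The ghosts of a pair meet within time $\ell^2x^\alpha$ with probability at
least $c\ell^{2-d}$, and then one of the two clusters has merged. The number
of light clusters falls by at least half the number of those which merge.
Hence
\[
 \frac1{n(u+\ell^2x^\alpha)}\ge\frac{1+c\ell^{2-d}}{n(u)}\ge\frac1{n(u)}+c\ell^2 .
\]
Iterate from time $0$, and let $u$ be the last time reached in $[0,t]$. Then
$u\le Cx^\alpha/n(u)$ and $t-u\le\ell^2x^\alpha\le Cx^\alpha/n(u)$, which
proves \eqref{light}. The first two bounds in \eqref{moments} follow by
applying \eqref{light} to dyadic classes of masses below $s(t)$, and $M_1=1$
to larger masses.

Let $U=\av{(m_t-1)(-\Delta)^{-1}(m_t-1)}$, where the inverse acts on functions
of mean zero. A jump from $v$ to $w$ adds $m_t(v)(1_w-1_v)$ to $m_t$, whether
or not it causes a merger. So the drift of $U$ is
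\[
 -2\av{(m_t-1)m_t^{1-\alpha}}+2(1-|\TT|^{-1})\av{m_t^{2-\alpha}}
 \le2\av{m_t^{1-\alpha}},
\]
where powers of $m_t$ vanish at empty sites. The spectrum of $-\Delta$ lies
in $[0,2]$, so $M_2(t)-1\le2\E U\le4\int_0^tM_{1-\alpha}\le Cs(t)$.

For the reference solution, \eqref{smol} gives $n'\le-\gamma x^{-\alpha}n^2$
and $M_2'=2\gamma M_{1-\alpha}$, and the same bounds follow.
\end{proof}

From now on $0<\alpha\le1/2$. Since $a_q(x)\le(qx)^\beta$ for
$0\le\beta\le1$, and $M_{2-\alpha}\le M_2^{1-\alpha}$, we obtain
\begin{equation}\label{ints}
\begin{split}
 \int_0^T\E\av{b_q(m_t)}\,dt&\le C\min\{qs,(qs)^{1/4}\},\\
 \int_0^T\E\av{a_q(m_t)b_q(m_t)}\,dt&\le C\min\{(qs)^2,(qs)^{1/4}\}.
\end{split}
\end{equation}

\subsection{A positive quadratic form}

\begin{lemma}\label{L:form}
Let $\nu$ be a finite signed measure on $(0,\infty)$ with
$\int x\,d|\nu|<\infty$. Put $\eta(q)=\int a_q\,d\nu$ and
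$\zeta(q)=\int b_q\,d\nu$. Then, with $c=c(\alpha)>0$,
\[
 \int_0^\infty\theta(q)\eta(q)\zeta(q)\,dq\ge c\Big(\int x^{1-\alpha}d\nu\Big)^2 .
\]
\end{lemma}

\begin{proof}
We have $a_q+a_r-a_{q+r}=a_qa_r$, and
$c_0\int_0^\infty a_r(x)r^{-1-\alpha}dr=x^\alpha$ for some $c_0>0$. Therefore
\[
 \eta(q)=c_0\int_0^\infty\big[\zeta(q)+\zeta(r)-\zeta(q+r)\big]r^{-1-\alpha}dr .
\]
The function $G(q)=\zeta(q)/q$ is a difference of two bounded, smooth,
decreasing functions which vanish at infinity, and
$G(0+)=\int x^{1-\alpha}d\nu$. The bracket above equals
$r(G(r)-G(q))+(q+r)(G(q)-G(q+r))$. Integrate up to $r=R$, change variable in
the second term, and let $R\to\infty$. This gives
\[
 \frac{\eta(q)}{c_0}=\int_q^\infty(G(q)-G(r))\,r\big[(r-q)^{-1-\alpha}-r^{-1-\alpha}\big]dr
 -\int_0^q(G(q)-G(r))\,r^{-\alpha}dr .
\]
Substituting $r=q/u$ and $r=qu$ respectively, we get
\[
 \theta(q)\eta(q)\zeta(q)=c_0\frac{G(q)}q\int_0^1
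 \big[j(u)(G(q)-G(q/u))-u^{-\alpha}(G(q)-G(qu))\big]du,
\]
where $j(u)=u^{\alpha-2}\big((1-u)^{-1-\alpha}-1\big)$. As $G$ has bounded
variation, $\int|G(q)-G(qu)|\,dq/q\le C\log(1/u)$, so we may integrate in $q$
first. Put $S(u)=\int(G(q)-G(qu))^2dq/q$. Use $2y(y-y')=(y-y')^2+y^2-y'^2$
and Frullani's formula $\int(G(qu)^2-G(q)^2)\,dq/q=G(0+)^2\log(1/u)$. The
result is
\[
 \int_0^\infty\theta\eta\zeta\,dq=\frac{c_0}2\int_0^1
 \Big[(j(u)-u^{-\alpha})S(u)+(j(u)+u^{-\alpha})G(0+)^2\log\frac1u\Big]du .
\]
Finally $j(u)\ge u^{\alpha-1}\ge u^{-\alpha}$, because $\alpha\le1/2$.
\end{proof}

We shall mostly use the following consequence. Suppose $(\phi,\psi)$ and
$(\Phi,\Psi)$ are the integrals of $(a_q,b_q)$ against two positive measures.
Since $(\phi-\Phi)(\psi-\Psi)\le\phi\psi+\Phi\Psi$, for any interval $Q$ we have
\begin{equation}\label{cut}
 -\int_Q\theta\,(\phi-\Phi)(\psi-\Psi)\,dq\le\int_{Q^c}\theta\,(\phi\psi+\Phi\Psi)\,dq .
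\end{equation}

\subsection{The mean-field limit}

The next lemma is the spatially constant case of our argument. We include it
to keep the paper self-contained.

\begin{lemma}\label{L:mf}
There is a unique $F$ as described before Theorem~\ref{T:main}. The reference
solution satisfies $s(t)\Phi(t,q/s(t))\to\Phi_F(q)$ for every $q>0$.
\end{lemma}

\begin{proof}
Let $t_1=1/\gamma$, so that $s(t_1)=1$. Consider two sequences of mean-field
solutions, with transforms $\Phi$ and $\tilde\Phi$ (we omit the index).
Assume that $\Phi(0+,q)$ and $\tilde\Phi(0+,q)$ tend to $q$, and that the
second moments at time $t_1$ are bounded. By \eqref{ode},
\[
 \gamma\int_0^{t_1}\Phi\Psi\,dt\le q-\Phi(t_1,q)\le\min\{q,Cq^2\},
\]
and likewise for $\tilde\Phi$. The function
$e=\Phi-\tilde\Phi-\tilde\Phi\log(\Phi/\tilde\Phi)$ is at least
$(\Phi-\tilde\Phi)^2/(2q)$, and satisfies
$\partial_te=-\gamma(\Phi-\tilde\Phi)(\Psi-\tilde\Psi)-\gamma\tilde\Psi e$.
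Thus \eqref{cut} gives, for every $K>1$,
\[
 \int_{1/K}^K\theta(q)e(t_1,q)\,dq\le o(1)+C(K^{-\alpha}+K^{\alpha-1}).
\]
Both transforms are $1$-Lipschitz in $q$, so
$\Phi(t_1,q)-\tilde\Phi(t_1,q)\to0$ for every $q$.

Let $\mu^\lambda_t$ be $\lambda$ times the image under $x\mapsto x/\lambda$ of
the reference solution at time $\lambda^{1+\alpha}t$. These are mean-field
solutions which satisfy the above assumptions as $\lambda\to\infty$. By
Lemma~\ref{L:mom} the measures $\mu^\lambda_{t_1}$ are bounded and tight on
$(0,\infty)$, with bounded second moments. So they converge to some $F$ with
first moment $1$ and finite second moment. By scaling, the transform of $\mu_t^\lambda$ tends to
$s(t)^{-1}\Phi_F(s(t)q)$. As $a_q$ and $b_q$ are bounded and continuous, the
limit solves \eqref{ode}, which is equivalent to \eqref{profile}. Any other
profile gives a mean-field solution with $\tilde\Phi(0+,q)=q$, and so equals
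$F$.
\end{proof}

From now on $\Phi$ and $\Psi$ refer to the reference solution.

\section{A Lyapunov function}\label{S:lyap}

For a function $\phi:\TT\to[0,\infty)$ and a number $\Phi>0$, define
\begin{equation}\label{defE}
 \cE(\phi,\Phi)=\max_{g:\TT\to(0,2]}
 \Big\{\gamma\av{(1-g^2)\phi}+\gamma\Phi\av{\log g^2}-\av{\Gamma g}\Big\}.
\end{equation}
The expression in braces is strictly concave in $g$, and tends to $-\infty$
when a value of $g$ tends to $0$. So the maximizer is unique, and $\cE$ may be
differentiated with the maximizer held fixed. Taking $g=1$ shows $\cE\ge0$,
and $\cE=0$ when $\phi\equiv\Phi$.

\begin{lemma}\label{L:lyap}
Let $\phi,\psi\ge0$ be functions of $(t,v)$, with $\phi$ Lipschitz in $t$.
Suppose $\partial_t\phi=\Delta\psi-\gamma\phi\psi+R$ and
$\partial_t\Phi=-\gamma\Phi\Psi$, where $\Phi(t)>0$ and $\Psi(t)\ge0$. Then for
almost every $t$,
\[
 \frac d{dt}\cE(\phi,\Phi)\le-\gamma^2\av{(\phi-\Phi)(\psi-\Psi)}+3\gamma\av{|R|}.
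\]
\end{lemma}

\begin{proof}
Let $g$ be the maximizer. The first order condition is
\begin{equation}\label{EL}
 2g\Delta g=\gamma(\phi g^2-\Phi)+\xi,
\end{equation}
where $\xi\ge0$ vanishes on $\{g<2\}$. On $\{g=2\}$ we have $\Delta g\le0$,
and hence $\xi\le\gamma\Phi$. Put $\chi=1-g^2$, so that $|\chi|\le3$. By
\eqref{EL},
\[
 \Delta\chi-\gamma\phi\chi=-\gamma(\phi-\Phi)-\xi-\Gamma g\le-\gamma(\phi-\Phi).
\]
Since $\psi\ge0$, it follows that
\begin{align*}
 \frac{d\cE}{dt}&=\gamma\av{\psi(\Delta\chi-\gamma\phi\chi)}+\gamma\av{\chi R}
 -\gamma^2\Phi\Psi\av{\log g^2}\\
 &\le-\gamma^2\av{(\phi-\Phi)(\psi-\Psi)}+3\gamma\av{|R|}
 -\gamma^2\Psi\av{\phi-\Phi+\Phi\log g^2}.
\end{align*}
It remains to see that the last average is nonnegative. Divide \eqref{EL} by
$g^2$, and note that $\av{\Delta g/g}\ge0$ because $y+1/y\ge2$. This gives
\[
 \av{\phi-\Phi+\Phi\log g^2}\ge\Phi\av{g^{-2}-1+\log g^2-\tfrac14 1_{\{g=2\}}}.
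\]
The function on the right is nonnegative where $g<2$, and equals $\log4-1>0$
where $g=2$.
\end{proof}

\begin{lemma}\label{L:coerc}
For $r>0$ and $0<\eps\le1/2$,
\[
 \gamma\av{|P_r\phi-\Phi|}\le\eps^{-1}\cE(\phi,\Phi)+\eps(\gamma\Phi+1/r).
\]
\end{lemma}

\begin{proof}
In \eqref{defE} take $g=\sqrt{1-\chi}$, with
$\chi=\eps P_r\,\mathrm{sign}(P_r\phi-\Phi)$. Then
$\av{\chi(\phi-\Phi)}=\eps\av{|P_r\phi-\Phi|}$ and
$\log(1-\chi)\ge-\chi-\eps^2$. Also
$\av{\Gamma g}\le\av{\Gamma\chi}\le2\eps^2\sup_{y\ge0}ye^{-2ry}\le\eps^2/r$.
\end{proof}

\section{Uniform integrability}\label{S:ui}

Let $H=s^{9/10}$. Since $d\ge3$,
\begin{equation}\label{Hbig}
 sH^{-d/2}\le s^{-7/20},\qquad s^3H^{-d/2-2}\le s^{-3/20}.
\end{equation}
For the rest of the paper $\phi$, $\psi$ and $\pi$ denote the smoothed fields
\[
 \phi_q(t)=P_H\,a_q(m_t),\qquad\psi_q(t)=P_H\,b_q(m_t),\qquad
 \pi(t)=P_H\,m_t^{1-\alpha}.
\]
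We often drop the index $q$.

\begin{lemma}\label{L:dual}
For $\lambda>q>0$ there is a random field $h(t,v)\ge0$ such that
$h+\min\{\phi,\lambda\}\le\lambda$, $\av h=\av{(\phi-\lambda)_+}$, and
\[
 \int_0^T\E\av{\psi(\phi-\lambda)_+}\,dt\le\int_0^T\E\av{\psi h}\,dt
 +CH^{-d/2}\min\{(qs)^2,(qs)^{1/4}\}.
\]
\end{lemma}

\begin{proof}
Consider
\[
 V(\phi)=\max_{\chi\ge0}\big\{\av{\chi(\phi-\lambda)}+\tfrac12\av{\chi\Delta\chi}\big\}.
\]
The maximum is attained, as $\av\phi\le q<\lambda$. The function $V$ is
nonnegative and increasing, and $V(\phi(0))=0$. A maximizer $\chi$ satisfies
$\phi+\Delta\chi\le\lambda$, with equality where $\chi>0$, and
$\Delta\chi\ge0$ where $\chi=0$. So $h=\Delta\chi+(\phi-\lambda)_+$ is
nonnegative and has the first two properties.

If $\av f=0$, expanding the quadratic about $\chi$ gives
\[
 V(\phi+f)\le V(\phi)+\av{\chi f}+\tfrac12\av{f(-\Delta)^{-1}f}.
\]
By \eqref{add}, after a jump from $v$ to $w$ the new field is at most $\phi+f$,
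with $f=a(m_t(v))P_H(1_w-1_v)$. Summing over jumps, the drift of $V(\phi(t))$
is at most
\[
 \av{\psi\Delta\chi}+p_{2H}(o)\av{a(m_t)b(m_t)}.
\]
Integrate in time, and use $V\ge0$ and \eqref{ints}.
\end{proof}

Take $\lambda=2q$ and add $\psi\min\{\phi,\lambda\}$ to both integrands. By
\eqref{ints} and \eqref{Hbig}, for every $q>0$,
\begin{equation}\label{Iq}
 \int_0^T\E\av{\phi_q\psi_q}\,dt\le\frac Cs\min\{(qs)^2,(qs)^{5/4}\}.
\end{equation}
Integrate against $\theta$, and apply Lemma~\ref{L:form} at each $(t,z)$ to
the measure $\sum_{v:m_t(v)>0}p_H(z-v)\delta_{m_t(v)}$. This yields
\begin{equation}\label{pi2}
 \int_0^T\E\av{\pi^2}\,dt\le Cs^{1-\alpha}.
\end{equation}

Until the end of Section~\ref{S:rate} we fix $K>1$ and let $q=q(T)$ be an
arbitrary point of
\[
 Q_K=[1/(Ks),K/s].
\]
Constants may depend on $K$, and all limits are uniform on $Q_K$. Choose
$(t,z)$ uniformly in $[0,T]\times\TT$, independently of the process. Then
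\[
 \hat\phi=s\phi,\qquad\hat\psi=T\psi,\qquad\hat\pi=s^\alpha\pi
\]
are random variables. We write $\EE$ for the expectation over the process and
$(t,z)$. Convergence in probability and in $L^p$ refers to this space.

\begin{lemma}\label{L:ui}
The variables $\hat\phi$ and $\hat\psi$ are bounded in $L^2$, and
$\hat\phi^2$ is uniformly integrable as $T\to\infty$. Hence so is
$\hat\phi\hat\psi$.
\end{lemma}

\begin{proof}
We have $\phi\le q^{1-\alpha}\pi$ and $\psi\le q\pi$, so the first claim
follows from \eqref{pi2}. In Lemma~\ref{L:dual},
$\av{h^2}\le\lambda\av{(\phi-\lambda)_+}$. By the Cauchy--Schwarz inequality,
for $\Lambda=s\lambda>K$,
\[
 \EE\,\hat\psi(\hat\phi-\Lambda)_+\le C\big(\Lambda\,\EE(\hat\phi-\Lambda)_+\big)^{1/2}+o(1).
\]
Now $\sum_{k\ge0}2^k(\hat\phi-2^k)_+\le2\hat\phi^2$. So for each $n$ there is
$k\in(n,2n]$ with $2^k\EE(\hat\phi-2^k)_+\le C/n$. When $2^n>K$ it follows that
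$\EE\,\hat\psi(\hat\phi-4^n)_+\le Cn^{-1/2}+o(1)$.

Separating the masses below and above $As$ gives
$\hat\phi\le CA^\alpha\hat\psi+A^{\alpha-1}\hat\pi$ for any $A>0$. Therefore
\[
 \limsup_{T\to\infty}\EE\,\hat\phi(\hat\phi-4^n)_+\le CA^\alpha n^{-1/2}+CA^{\alpha-1}.
\]
Let $n\to\infty$ and then $A\to\infty$.
\end{proof}

\section{The rate of coalescence}\label{S:rate}

Let $\tau=Hs^\alpha$, which is $o(T)$. A bar denotes the time average over
$(t-\tau,t]$, with the convention that $\phi=\phi(0)$ and $\psi=0$ at negative
times. Define
\[
 L(t,z)=\frac1\tau\sum a(x)a(y)\,p_H(z-v),
\]
where the sum is over all mergers during $(t-\tau,t]$, $x$ and $y$ are the
masses that merge, and $v$ is the site of the merger. By \eqref{add}, the
increment of $\phi(\cdot,z)$ over this interval is $-\tau L$ plus the sum,
over all jumps $v\to w$, of $a(m(v))(p_H(z-w)-p_H(z-v))$. Compensating the
latter sum, we find
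\begin{equation}\label{exact}
 \partial_t\bar\phi=\Delta\bar\psi-L+\cN,
\end{equation}
where $\tau\cN$ is a martingale increment. By \eqref{heat},
\[
 \E\,\cN(t,z)^2\le C\tau^{-2}H^{-d/2-1}\int_{(t-\tau)_+}^t\E\av{a(m_u)b(m_u)}\,du .
\]
Together with \eqref{ints} and \eqref{Hbig}, this gives
\begin{equation}\label{noise}
 \EE(sT\cN)^2\le Cs^3H^{-d/2-2}\to0 .
\end{equation}
Our task is to replace $L$ by $\gamma\bar\phi\bar\psi$ in \eqref{exact}.

\subsection{Approximation by ghosts}

Let $N=H\log s$ and $\tau'=Ns^\alpha$, so that $\tau\ll\tau'\ll T$. Fix
$\delta\in(0,1)$ and $A>1$. In this subsection and the next,
$t\in[\delta T,T]$. Constants may depend on $\delta$, and those written $C_A$
may depend on $A$ as well. The terms $o(1)$ are for fixed $\delta$ and $A$.

Start ghosts at time $t_0=t-\tau'$, and write $\FF=\FF_{t_0}$. Put
$\eps_t=s(M_0(t_0)-M_0(t))$. The clusters at time $t_0$ which merge by time
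$t$ have mean density at most $2\eps_t/s$. Since $M_0$ is nonincreasing,
\eqref{moments} gives
\begin{equation}\label{few}
 \frac1T\int_{\delta T}^T\eps_t\,dt\le C\tau'/T\to0 .
\end{equation}
Call a cluster \emph{regular} if its mass lies in $[s/A,As]$. Let $\cI$ be
the set of regular clusters at time $t_0$ with $|x_i-z|\le A\sqrt N$. Define
\[
 w_i=p_{D_i\tau'}(z-x_i),\qquad\phi^*=\sum_{i\in\cI}a(m_i)w_i,\qquad
 \psi^*=\sum_{i\in\cI}b(m_i)w_i .
\]
For $i\in\cI$ we have $A^{-\alpha}N\le D_i\tau'\le A^\alpha N$, so $w_i$ is of
order $N^{-d/2}$ for fixed $A$.

\begin{lemma}\label{L:ghost}
Uniformly in $u\in[t-\tau,t]$,
\[
 s\,\E|\phi(u,z)-\phi^*|+T\,\E|\psi(u,z)-\psi^*|\le CA^{-\alpha}+C_A\eps_t+o(1).
\]
\end{lemma}

\begin{proof}
By translation invariance, discarding a class of clusters costs its mean
density, weighted by $sa$ or $Tb$. By \eqref{light} and $M_1=1$, the clusters
which are not regular at time $u$ cost at most $CA^{-\alpha}$. At a further
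cost of $C_A\eps_t$ we replace the remaining clusters by the ghosts of all
clusters that are regular at time $t_0$.

Given $\FF$, the ghosts are independent, and each contributes at most
$C_AsH^{-d/2}=o(1)$ to $s\phi$ or $T\psi$. So these sums may be replaced by
their conditional means, in which cluster $i$ has weight
$p_{H+D_i(u-t_0)}(z-x_i)$. By \eqref{heat}, this kernel is within $o(1)$ of
$p_{D_i\tau'}$ in $\ell^1$. Finally, by Chebyshev's inequality, $p_{D_i\tau'}$
gives mass at most $A^{\alpha-2}$ to distances greater than $A\sqrt N$.
\end{proof}

By \eqref{few}, and since $\delta$ and $A$ are arbitrary, $s(\bar\phi-\phi)$
and $T(\bar\psi-\psi)$ tend to $0$ in probability. Time averaging preserves
the conclusions of Lemma~\ref{L:ui}, by Jensen's inequality. Hence
\begin{equation}\label{bars}
 s(\bar\phi-\phi)\to0\text{ in }L^2,\qquad T(\bar\psi-\psi)\to0\text{ in }L^1,
 \qquad sT(\bar\phi\bar\psi-\phi\psi)\to0\text{ in }L^1 .
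\end{equation}

\subsection{Lower bound estimates}

\begin{lemma}\label{L:lower}
We have $sT(\gamma\phi\psi-L)_+\to0$ in probability.
\end{lemma}

\begin{proof}
Let $\cG=\{|\cI|\le A^{d+1}N^{d/2}/s\}$. This event belongs to $\FF$, and
$\P(\cG^c)\le C/A$. By Lemma~\ref{L:ghost} and the tightness of $\hat\phi$ and
$\hat\psi$, it suffices to show that $sT(\gamma\phi^*\psi^*-L)_+\to0$ in
probability on $\cG\cap\{t\ge\delta T\}$, for fixed $\delta$ and $A$. We
condition on $\FF$ and assume that $\cG$ holds.

Let $\sigma_{ij}$ and $v_{ij}$ be the time and place of the first meeting of
$X_i$ and $X_j$, and put
\[
 Z=\frac1\tau\sum_{i<j\text{ in }\cI}a(m_i)a(m_j)\,p_H(z-v_{ij})
 1_{\{t-\tau<\sigma_{ij}\le t\}}.
\]
Let $Z'$ be the part of this sum for which $i$ or $j$ has merged before
$\sigma_{ij}$. The other terms are true mergers, so $L\ge Z-Z'$.

\medskip\noindent\emph{The mean of $Z$.}
Put $\rho_u(v,w)=\P(X_i(u)=v,\,X_j(u)=w,\,\sigma_{ij}>u\mid\FF)$. The density
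of $(\sigma_{ij},v_{ij})$ at $(u,v)$ is
\begin{equation}\label{density}
 \frac1{2d}\sum_{w\sim v}\big(D_i\rho_u(w,v)+D_j\rho_u(v,w)\big).
\end{equation}
Suppose $|x_i-x_j|\ge\log s$ and $u\in(t-\tau,t]$, and let $v,w$ be neighbors
within distance $\sqrt N(\log s)^{-1/4}$ of $z$. Such sites carry all but
$o(1)$ of the mass of $p_H(z-\cdot)$. We claim that
\begin{equation}\label{pair}
 \rho_u(v,w)\ge(\gamma-o(1))w_iw_j .
\end{equation}
First require only that there is no meeting in $[u-\tau,u]$, and run the two
walks backwards from $(v,w)$. For a time $\tau$ they avoid each other with
probability at least $\gamma-o(1)$, and they move $o(\sqrt N)$ with probability
$1-o(1)$. The local limit theorem for the remaining time then gives the right
side of \eqref{pair}. We must subtract the paths which meet earlier. A meeting
in the first half of $[t_0,u]$ has probability $o(1)$, as
$|x_i-x_j|\to\infty$. For the backward walks, a meeting between the midpoint
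and $u-\tau$ has probability $o(1)$, by transience. In both cases the other
half of the interval contributes a factor at most $C_AN^{-d}$. This proves
\eqref{pair}.

There are at most $C|\cI|(\log s)^d$ pairs $(i,j)$ with $|x_i-x_j|<\log s$,
including those with $i=j$. They contribute $o(1/(sT))$ to $\phi^*\psi^*$.
Summing over the other pairs,
\begin{equation}\label{meanZ}
 \E(Z\mid\FF)\ge\gamma\phi^*\psi^*-o(1/(sT)).
\end{equation}

\medskip\noindent\emph{The variance of $Z$.}
Let $n_i$ be the number of other ghosts from $\cI$ that $X_i$ meets during
$(t-\tau,t]$, and let $J_i$ be its number of jumps in this interval. Given
$X_i$, these meetings are independent, and each has probability at most
$C_AN^{-d/2}(J_i+H)$. As $H\le s$, we get $\E(n_i^2\mid\FF)\le C_A$. Deleting
the terms that involve $i$ changes $Z$ by at most $C\tau^{-1}H^{-d/2}n_i$. By
the Efron--Stein inequality and \eqref{Hbig},
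\begin{equation}\label{varZ}
 (sT)^2\,\mathrm{Var}(Z\mid\FF)\le C_A(sT)^2\tau^{-2}H^{-d}|\cI|
 \le C_As^3H^{-d/2-2}(\log s)^{d/2}\to0 .
\end{equation}

\medskip\noindent\emph{The mean of $Z'$.}
Let $\kappa_i$ be the conditional probability that cluster $i$ merges during
$[t_0,t]$. Fix $i$ and $j$, and run the system from time $t_0$ with these two
clusters deleted, using the same clocks for the others. Let $O$ be the set of
space-time points that this reduced system occupies. Given $\FF$, it is
independent of $X_i$ and $X_j$. Until the first merger of $i$ or $j$, the true
system consists of the reduced system and these two ghosts. So the pair
contributes to $Z'$ only if $X_i$ or $X_j$ hits $O$ before $\sigma_{ij}$.

Let $Y$ be an independent walk of rate $D_i$, run backwards in time from
$(u,v)$ to time $t_0$. Condition on $O$ and split $[t_0,u]$ at its midpoint as
above. We obtain
\begin{multline*}
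 \P(X_i(u)=v,\,X_j(u)=w,\,X_i\text{ hits }O\text{ before }u\mid\FF)\\
 \le C_AN^{-d}\big[\P(X_i\text{ hits }O\text{ before }u\mid\FF)
 +\P(Y\text{ hits }O\mid\FF)\big].
\end{multline*}
If neither $i$ nor $j$ merges by time $t$, then up to that time $X_i$ avoids
$O$, and $O$ is contained in the set occupied by the true system. The bracket
is therefore at most
\[
 2\kappa_i+2\kappa_j+\P(Y\text{ meets a true cluster}\mid\FF).
\]

If $Y$ meets a true cluster, then $Y(t_0)$ is occupied, or a cluster jumps
onto $Y$, or $Y$ jumps onto an occupied site. For $y\in\TT$ put
\[
 W(y)=1_{\{m_{t_0}(y)>0\}}+\#\{\text{jumps to $y$ during }[t_0,t]\}
 +(A/s)^\alpha\int_{t_0}^t1_{\{m_r(y)>0\}}\,dr .
\]
Masses are at least $1$, so $M_{-\alpha}\le M_{1/20-\alpha}$. Thus
\eqref{moments} gives $\E W(y)\le C_As^{1/20}\tau'/T\le C_As^{-1/20}\log s$.
When we compute the mean of $Z'$ as in \eqref{density}, the starting point of
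$Y$ is distributed according to $p_H(z-\cdot)$ or its average over neighbors.
So the law of $Y$ at any time is bounded by $k(z-\cdot)$, where
\[
 k=(2+\Delta)\sup\{p_r:H\le r\le H+A^\alpha N\}.
\]
By the last bound in \eqref{heat}, $\sum_yk(y)\le C_A\log s$. The probability
that $Y$ meets a true cluster is then at most $\E(\Upsilon\mid\FF)$, where
$\Upsilon=\sum_yk(z-y)W(y)$. This variable does not depend on $i$ and $j$, and
$\E\Upsilon\to0$. The same bounds hold with $i$ and $j$ exchanged, so
\[
 \E(Z'\mid\FF)\le C_As^{-\alpha}N^{-d}\,|\cI|\sum_{i\in\cI}
 \big(\kappa_i+\E(\Upsilon\mid\FF)\big).
\]
By translation invariance $\E\sum_{i\in\cI}\kappa_i\le C_AN^{d/2}\eps_t/s$.
Hence $sT\,\E(Z';\cG)\le C_A\eps_t+o(1)$. Together with \eqref{few},
\eqref{meanZ} and \eqref{varZ}, this completes the proof.
\end{proof}

\subsection{Upper bound estimates}

\begin{lemma}\label{L:upper}
We have $sT\,\EE L\le\gamma\,\EE\hat\phi\hat\psi+o(1)$.
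\end{lemma}

\begin{proof}
Let $G_H=\int_0^{2H}p_r\,dr$. Then $G_H\ge0$, $G_H(o)\to1/\gamma$, and
$\Delta G_H=p_{2H}$ away from $o$. Write $a_v=a(m_t(v))$, and consider
\[
 B(t)=\frac1{|\TT|}\sum_{v\ne w}a_va_wG_H(v-w).
\]
Split each jump into a move, followed by a merger if the target is occupied.
The moves give $B$ the drift
\[
 \frac2{|\TT|}\sum_{v\ne w}b(m_t(v))\,a_w\,p_{2H}(v-w)\le2\av{\phi\psi}.
\]
A merger of masses $x$ and $y$ deletes the term $2a(x)a(y)G_H(o)/|\TT|$. By
\eqref{add} it can only decrease the remaining sum. Since $B(T)\ge0$,
\[
 2G_H(o)\int_0^T\E\av L\,dt\le B(0)+2\int_0^T\E\av{\phi\psi}\,dt .
\]
Multiply by $s$, and note that $sB(0)\le2sHq^2\to0$.
\end{proof}

By Lemma~\ref{L:ui}, the convergence in Lemma~\ref{L:lower} holds in $L^1$.
Since $|y|=y+2(-y)_+$, Lemma~\ref{L:upper} now gives
$sT\,\EE|L-\gamma\phi\psi|\to0$. Combining this with \eqref{exact},
\eqref{noise} and \eqref{bars}, we have proved that, uniformly in $q\in Q_K$,
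\begin{equation}\label{kinetic}
 \partial_t\bar\phi=\Delta\bar\psi-\gamma\bar\phi\bar\psi+R,\qquad
 \int_0^T\E\av{|R|}\,dt=o(1/s).
\end{equation}

\section{Completing the proofs}\label{S:end}

\subsection{The density and the law of the mass}

\begin{lemma}\label{L:lln}
For fixed $q,r>0$, we have
$\E\big|sP_{rs}\bar\phi_{q/s}(T)(o)-\Phi_F(q)\big|\to0$.
\end{lemma}

\begin{proof}
Write $\cE_q=\cE(\bar\phi_q(T),\Phi(T,q))$. At time $0$ the field $\bar\phi_q$
is identically $\Phi(0,q)$. By Lemma~\ref{L:lyap} and \eqref{kinetic},
uniformly in $q\in Q_K$,
\[
 \E\cE_q\le-\gamma^2\int_0^T\E\av{(\bar\phi-\Phi)(\bar\psi-\Psi)}\,dt+o(1/s).
\]
By \eqref{bars} we may remove the bars. Indeed $s\Phi\le K$, and
$T\Psi\le C(t/T)^{-\alpha/(1+\alpha)}$ is bounded in $L^2$. Now integrate
against $\theta$ over $Q_K$, and apply \eqref{cut} at each point of
space-time:
\[
 \int_{Q_K}\theta\,\E\cE_q\,dq\le\gamma^2\int_{Q_K^c}\theta\int_0^T
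 \big(\E\av{\phi\psi}+\Phi\Psi\big)\,dt\,dq+o(s^{1-\alpha}).
\]
We have $\gamma\int_0^T\Phi\Psi\,dt\le q-\Phi(T,q)\le\min\{q,Cq^2s\}$. With
\eqref{Iq} this bounds the right side by
\[
 C\big(K^{-\alpha}+K^{\alpha-3/4}\big)s^{1-\alpha}+o(s^{1-\alpha}),
\]
where $C$ does not depend on $K$. Since $\cE_q\ge0$ and $K$ is arbitrary, the
function $q\mapsto s\,\E\cE_{q/s}$ tends to $0$ in $L^1$ on every compact
subset of $(0,\infty)$.

Apply Lemma~\ref{L:coerc} with $rs$ in place of $r$, and let $\eps\to0$ after
$T\to\infty$. By Lemma~\ref{L:mf} and translation invariance, the claimed
limit holds after integration over compact sets of $q$. It holds for every
$q$ because $\bar\phi_q$ is increasing in $q$ and $\Phi_F$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
For the process on $\Z^d$ let $u(t,q)=\E\,a_q(m_t(o))$. By \eqref{add}, this is
nonincreasing in $t$. Lemma~\ref{L:lln} and the coupling of
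Section~\ref{S:defs} give $s\,\bar u(T,q/s)\to\Phi_F(q)$. Thus
$\limsup s\,u(T,q/s)\le\Phi_F(q)$. Using the horizon $\lambda^{1+\alpha}T$ with
$\lambda>1$, we also get $\liminf s\,u(T,q/s)\ge\Phi_F(\lambda q)/\lambda$.
Let $\lambda\downarrow1$ to conclude that
\begin{equation}\label{final}
 s\,u(T,q/s)\to\Phi_F(q),\qquad q>0 .
\end{equation}
The measures $s\,\P(m_T(o)/s\in dx)$, restricted to $(0,\infty)$, are bounded
and tight there, by \eqref{light} and $M_1=1$. A finite measure on
$(0,\infty)$ is determined by the integrals of the functions $a_q$. So these
measures converge weakly to $F$, and their total masses converge to $c_\alpha$.
\end{proof}

\subsection{The Poisson limit}

\begin{proof}[Proof of Theorem~\ref{T:poisson}]
We first remove the time average from Lemma~\ref{L:lln}. For
$t\in[T-\tau,T]$, decompose the increment of $P_{rs}\phi_{q/s}$ over $[t,T]$
as in \eqref{exact}. By \eqref{heat} and \eqref{moments}, the drift has mean
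absolute value $O(\tau/(sT))$, and the martingale has variance
$O(s^{-d/2-1})$. The merger term has mean $o(1/s)$ by \eqref{final}. So all
three terms are $o(1/s)$ in mean. Also $p_{rs+H}-p_{rs}\to0$ in $\ell^1$. Since
the mean measures are tight, it follows that for each $r>0$,
\begin{equation}\label{local}
 s\sum_{v:\,m_T(v)>0}p_{rs}(v)\,\delta_{m_T(v)/s}\longrightarrow F
 \quad\text{weakly, in probability.}
\end{equation}
By the coupling this holds on $\Z^d$, and on any larger torus.

Fix $\lambda\in(0,1)$ and start ghosts at time $t_0=\lambda^{1+\alpha}T$. Let
$F_\lambda$ be $\lambda^{-1}$ times the image of $F$ under $x\mapsto\lambda x$.
For $f\in C_c(\R^d\times(0,\infty))$, the conditional mean of
$\sum_if(X_i(T)/s^{1/d},m_i/s)$ given $\FF_{t_0}$ is
\[
 \sum_i\sum_vp_{r(m_i/s)s}(v-x_i)\,f(v/s^{1/d},m_i/s),\qquad
 r(x)=\gamma^{-1}(1-\lambda^{1+\alpha})x^{-\alpha}.
\]
As $s^{1/d}=o(\sqrt s)$, replacing $v$ by $o$ in the kernel changes this by
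$o(1)$ in mean. By \eqref{heat}, replacing $r(\cdot)$ by a close step function
changes it by an arbitrarily small amount in mean. Choose the steps away from
the atoms of $F_\lambda$. Then \eqref{local} at time $t_0$ shows that the
conditional mean converges in probability to $\iint f\,dz\,F_\lambda(dx)$.

Given $\FF_{t_0}$, the ghosts are independent, and each gives a point in the
support of $f$ with probability $O(s^{1-d/2})=o(1)$. Their point process
therefore converges to the Poisson process with intensity
$dz\otimes F_\lambda$.

The ghost process and the true process differ only through mergers during
$[t_0,T]$. In a fixed bounded region of rescaled space, the mean number of
points at which they differ is at most $Cs(M_0(t_0)-M_0(T))$. By
Theorem~\ref{T:main} this tends to $Cc_\alpha(\lambda^{-1}-1)$. Letting
$\lambda\uparrow1$ completes the proof.
\end{proof}

\end{document}
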